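\documentclass[11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=magenta,citecolor=cyan]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{{\mathbf F}}
\newcommand{\Q}{{\mathbf Q}}
\newcommand{\Z}{{\mathbf Z}}
\newcommand{\bA}{{\mathbf A}}
\newcommand{\Gm}{{\mathbf G}_m}
\newcommand{\Ga}{{\mathbf G}_a}
\newcommand{\LL}{{\mathbb L}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\Kb}{\overline{K}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
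\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Var}{Var}

\title{A motivic Mackey formula in Deligne--Lusztig theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Mackey formula for Lusztig induction was recently proved for virtual characters by Cotner. We show that it holds for the Deligne--Lusztig varieties themselves, as an identity in the equivariant Grothendieck ring of varieties modulo $\LL-1$, and that the same is true of independence of the parabolic. Both statements follow for $\ell$-permutation bimodules, and hence for Green rings, at every non-defining prime $\ell$. The relation $\LL=1$ is forced. The proof is by torus localization and uses no character theory.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a reductive group over a finite field $\F_q$ of characteristic $p$, with Frobenius endomorphism $F$. (We allow $G$ to be disconnected and $F$ to be of Suzuki or Ree type; see \S\ref{ss:notation}.) If $P=L\ltimes U$ is a parabolic subgroup of $G_{\ol\F_q}$ with $F$-stable Levi factor $L$, then $G^F\times L^F$ acts on the \emph{Deligne--Lusztig variety}
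\[
Y_U^G=\{x\in G: x^{-1}F(x)\in U\}
\]
by $(g,l)\cdot x=gxl^{-1}$. The alternating sum of its compactly supported cohomology groups defines \emph{Lusztig induction} $R_{L,P}^G$ and \emph{Lusztig restriction} ${}^*R_{L,P}^G$ \cite{Lus76}. Given a second such parabolic $Q=M\ltimes V$, the \emph{Mackey formula} is the identity
\begin{equation}\label{eqn:mackey}
{}^*R^G_{L,P}\circ R^G_{M,Q}=\sum_{w\in L^F\backslash S^F/M^F}R^L_{L\cap{}^wM,\,L\cap{}^wQ}\circ{}^*R^{{}^wM}_{L\cap{}^wM,\,P\cap{}^wM}\circ\ad w,
\end{equation}
where $S=S(L,M)$ is the set of $g\in G$ for which $L\cap{}^gM$ contains a maximal torus of $G$.

For virtual characters and connected $G$, this formula was established in stages:
\begin{enumerate}
\item for $F$-stable $P$ and $Q$, by Deligne \cite[Lemma 2.5]{LS79},
\item when $L$ or $M$ is a torus, by Deligne--Lusztig \cite[Theorem 6.8]{DL76}, \cite[Theorem 7]{DL83},
\item for large $q$, by Bonnaf\'e \cite{Bon98},
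\item for $q>2$, and in most cases for $q=2$, by Bonnaf\'e--Michel \cite{BM11} and Taylor \cite{Tay18},
\item for all $q$, by Cotner \cite[Theorem 1.1]{Cot26}, who reduces to (3) using the theorem of Gaitsgory--Rozenblyum--Varshavsky \cite[Theorem 8.7.2]{GRV26} that $R_{L,P}^G$ does not depend on $P$.
\end{enumerate}
Some disconnected cases are treated in \cite{DM94}. For Mackey formulas concerning parabolic induction of sheaves, see \cite[Lemma 4.3.2]{Ete25} and \cite{BH26}.

In case (1) much more is known. The formula comes from an isomorphism of permutation bimodules, and once $p$ is inverted these bimodules do not depend on the parabolic \cite{DD93}, \cite{HL94}. One can therefore apply both facts to modular representations without passing to composition factors. For general $P$, the closest result we know in this direction is \cite[Theorem 1.3]{BDR17}, which compares the derived induction functors of two parabolics on a given Lusztig series, under conditions on their relative position. Our aim is to lift the Mackey formula and independence of the parabolic from characters to varieties, with no hypotheses. The modular statements will follow from this.

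Fix a field $\F_q\subset k\subset\ol\F_q$ over which $P$ and $Q$ are defined. For a finite group $\Gamma$, let $K_0^\Gamma(\Var_k)$ be the group generated by the classes of quasi-projective $k$-varieties with $\Gamma$-action, subject to the following relations:
\begin{enumerate}[label=(R\arabic*)]
\item $[X]=[X']+[X\setminus X']$ if $X'\subset X$ is closed and $\Gamma$-stable,
\item $[E]=[B\times\bA^d]$ if $E\to B$ is an equivariant \emph{affine bundle} of rank $d$, i.e., an equivariant torsor under an equivariant vector bundle of rank $d$,
\item $[X]=[X']$ if there is an equivariant morphism $X\to X'$ which is bijective on $\ol\F_q$-points.
\end{enumerate}
Here $\Gamma$ acts trivially on $\bA^d$. This is the usual equivariant Grothendieck ring \cite[Definition 4.1]{Har16}, with the modification (R3) that is customary in characteristic $p$ \cite{NS11}. Put
\[
\LL=[\bA^1],\qquad \Kb(\Gamma)=K_0^\Gamma(\Var_k)/(\LL-1).
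\]
Each of $G^F$ and $L^F$ acts freely on $Y_U^G$. Hence, for any auxiliary finite group $\Theta$, the rules
\[
R_{L,P}^G[X]=[(Y_U^G\times X)/L^F],\qquad {}^*R_{L,P}^G[X]=[(Y_U^G\times X)/G^F]
\]
define homomorphisms $\Kb(L^F\times\Theta)\rightleftarrows\Kb(G^F\times\Theta)$.

\begin{theorem}\label{theorem:main}
Let $\Theta$ be any finite group.
\begin{enumerate}
\item The Mackey formula \eqref{eqn:mackey} holds as an identity of maps $\Kb(M^F\times\Theta)\to\Kb(L^F\times\Theta)$. In particular, in $\Kb(L^F\times M^F)$ we have
\begin{equation}\label{eqn:kernels}
\bigl[(Y_U^G\times Y_V^G)/G^F\bigr]=\sum_{w\in L^F\backslash S^F/M^F}\bigl[(Y^L_{L\cap{}^wV}\times Y^{{}^wM}_{U\cap{}^wM})/(L\cap{}^wM)^F\bigr],
\end{equation}
where $M^F$ acts on the term indexed by $w$ through $\ad w$.
\item The class $[Y_U^G]\in\Kb(G^F\times L^F)$ and the maps $R_{L,P}^G$ and ${}^*R_{L,P}^G$ are the same for all parabolic $k$-subgroups $P$ with Levi factor $L$.
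\end{enumerate}
\end{theorem}

Taking $\ell$-adic Euler characteristics recovers \cite[Theorem 1.1]{Cot26} and the independence theorem of \cite{GRV26}. Neither is used in our proof, nor is any other known case of \eqref{eqn:mackey}.

One can also apply finer invariants. Let $\ell\neq p$ be a prime. An \emph{$\ell$-permutation module} is a direct summand of a finitely generated permutation $\Z_\ell\Gamma$-module. Rickard \cite{Ric94} represents $R\Gamma_c(X,\Z_\ell)$ by a bounded complex $C(X)$ of such modules, canonical up to homotopy. For a complex $C$, write $C^{\mathrm{ev}}$ and $C^{\mathrm{odd}}$ for the sums of its terms of even and odd degree.

\begin{corollary}\label{cor:bimodules}
Let $\ell\neq p$ be any prime. Let $C_1$ and $C_2$ be the complexes of $(\Z_\ell L^F,\Z_\ell M^F)$-bimodules obtained from the two sides of \eqref{eqn:mackey} on replacing each Lusztig induction or restriction by the Rickard complex of its variety, and composition by tensor product. Then there is an isomorphism of bimodules
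\[
C_1^{\mathrm{ev}}\oplus C_2^{\mathrm{odd}}\cong C_1^{\mathrm{odd}}\oplus C_2^{\mathrm{ev}}.
\]
The same is true of $C_1=C(Y_U^G)$ and $C_2=C(Y_{U'}^G)$ if $L\ltimes U$ and $L\ltimes U'$ are two parabolics with Levi factor $L$.
\end{corollary}

Thus the Mackey formula becomes an isomorphism of exact functors once its negative terms are moved to the other side. In particular, over any commutative $\Z_\ell$-algebra, the Mackey formula and independence of the parabolic hold in \emph{Green rings}, that is, in Grothendieck groups of modules in which only split exact sequences give relations.

One would most like to have \eqref{eqn:mackey} as an isomorphism of complexes, or at least without setting $\LL=1$. Both hopes are false, however the terms are normalized.

\begin{proposition}\label{prop:sharp}
In (1) and (2), let $G=\SL_2$, let $L$ be a split and $M$ a nonsplit maximal torus, and let $k\supset\F_{q^2}$. The right sides of \eqref{eqn:mackey} and \eqref{eqn:kernels} are then empty sums.
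\begin{enumerate}
\item For any bounded complexes of finite-dimensional $\ol\Q_\ell$-bimodules which induce ${}^*R_{L,P}^G$ and $R_{M,Q}^G$ on characters, the tensor product over $G^F$ is not acyclic.
\item After forgetting the group action, the left side of \eqref{eqn:kernels} is $\LL(\LL-1)\in K_0(\Var_k)$. So \eqref{eqn:kernels} holds in a quotient ring of $K_0(\Var_k)[\LL^{-1}]$ only if $\LL=1$ in that ring.
\item If \textup{(R2)} is imposed only for vector bundles, then \eqref{eqn:kernels} fails for $G=\GL_3$ and every $q>2$.
\end{enumerate}
\end{proposition}

We do not know whether (R3) can be omitted.

Let us describe the proof of Theorem~\ref{theorem:main}. Up to affine bundles, the left side of \eqref{eqn:kernels} is the set $\{g\in G: F(g)\in UgV\}$, and the right side is the part of this set lying in $S$. Let $\lambda\colon\Gm\to L$ be the sum of the coroots attached to the roots in $U$. It is central in $L$, and $S/M$ is its fixed locus in $G/M$. So \eqref{eqn:kernels} has the shape of a localization formula for $\lambda$. The obstacle is that $\lambda$ does not preserve the condition $F(g)\in UgV$. The next theorem says that one may localize nevertheless. In it, $L\times M$ acts on $G$ by $(l,m)\cdot g=lgm^{-1}$.

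\begin{theorem}\label{theorem:localization}
Let $X$ be a $k$-variety with an action of $L\times M$, let $a,b\colon X\to G$ be equivariant $k$-morphisms, and let $\Omega\subset X$ be an $(L\times M)$-stable constructible subset defined over $k$. Suppose that no point of $\Omega$ is fixed by a cocharacter of $L\times M$ of the form $(\lambda^n,\beta)$ with $n\geq1$. Then
\[
Z=\{\omega\in\Omega: F(a(\omega))\in U\,b(\omega)\,V\}
\]
has class $0$ in $\Kb(L^F\times M^F)$. More precisely, $Z\sim0$ in the sense of \S\ref{sec:prelim}.
\end{theorem}

The idea is to correct $\lambda$ by a cocharacter $\beta$ of $M$ which depends on the point $\omega$. When $L$ and $M$ are tori, this is the torus action of Deligne--Lusztig \cite[\S 6]{DL76}. In general, $\beta$ has to solve a Lang equation modulo the unipotent radical of a parabolic of $M$ which need not be $F$-stable. We solve it by a refinement procedure due to B\'edard \cite{Bed85} and Lusztig \cite{Lus07} (Lemma~\ref{lemma:bedard}). The solutions form a single orbit of a connected unipotent group (Lemma~\ref{lemma:cocharacters}), so adjoining $\beta$ to the data does not change the class (Lemma~\ref{lemma:unipotent}). On the set of pairs $(\omega,\beta)$ there is then a genuine action of $\Gm$.

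\subsection{Notation}\label{ss:notation}

Throughout, $G$ is a smooth affine $\F_q$-group with $G^\circ$ reductive, and $F$ is an $\F_q$-endomorphism of $G$, some power of which is the $q$-Frobenius endomorphism. A parabolic subgroup with Levi factor $L$ is a closed subgroup $P=L\ltimes U$ such that $P^\circ$ is parabolic in $G^\circ$, with unipotent radical $U$ and Levi factor $L^\circ$. We write ${}^gH=gHg^{-1}$ and $\wp(x)=x^{-1}F(x)$. By the Lang--Steinberg theorem \cite[\S 10]{Ste68}, the map $\wp$ is surjective on each connected $F$-stable subgroup.

Varieties are reduced and quasi-projective. Subgroups and intersections carry their reduced structure, and points are $\ol\F_q$-points. The cocharacter $\lambda$ does not depend on the maximal torus of $L^\circ$ used to define it, so it is defined over $k$ and centralized by $L$. It pairs positively with the roots in $U$, and its centralizer in $G^\circ$ is $L^\circ$.

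\section{Preliminaries on Grothendieck rings}\label{sec:prelim}

A \emph{constructible $\Gamma$-set} is a constructible set of points of a $\Gamma$-variety which is stable under $\Gamma$ and $\Gal(\ol\F_q/k)$. It is a finite disjoint union of $\Gamma$-stable subvarieties, so it has a class by (R1).

\begin{lemma}\label{lemma:gm}
If $\Gm$ acts on a $\Gamma$-variety $X$ without fixed points, commuting with $\Gamma$, then $[X]=0$ in $\Kb(\Gamma)$.
\end{lemma}

\begin{proof}
By noetherian induction we may replace $X$ by any nonempty open subset stable under $\Gm\times\Gamma$. By Sumihiro's theorem \cite{Sum74}, the smooth locus of $X_{\ol\F_q}$ has a dense $\Gm$-stable affine open subset. Intersecting its translates under $\Gamma$ and the Galois group, we may assume that $X=\Spec R$ is smooth and affine. Passing to a component and its stabilizer, we may assume that $R=\bigoplus_i R_i$ is a graded domain.

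The degrees which occur generate a subgroup $d\Z$ with $d>0$. After inverting the product of the $\Gamma$-translates of a suitable nonzero homogeneous element, $R$ contains a unit $t$ of degree $d$. Then $R=R_0[t^{\pm1}]$, and $X$ is the complement of the zero section in the equivariant line bundle $\Spec R_0[t]\to\Spec R_0$. Hence $[X]=(\LL-1)[\Spec R_0]$.
\end{proof}

Quotients by non-free actions need not respect (R2), so we will work with a finer equivalence relation than equality in $\Kb$. Call a $(\Gamma\times\Gamma')$-variety \emph{bifree} if each of $\Gamma$ and $\Gamma'$ acts freely. Consider the abelian group generated by the bifree varieties, subject to (R1), (R3) and the following relations, all imposed only among bifree varieties:
\begin{enumerate}
\item[(R2$'$)] $[E]=[B]$ if $E\to B$ is an equivariant affine bundle,
\item[(R4)] $[Y]=0$ if $\Gm$ acts on $Y$ without fixed points, commuting with $\Gamma\times\Gamma'$.
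\end{enumerate}
We write $\sim$ for equality in this group.

\begin{lemma}\label{lemma:operators}
Let $Y\sim Y'$ be bifree $(\Gamma\times\Gamma')$-varieties. For every $(\Gamma'\times\Theta)$-variety $X$ we have $[(Y\times X)/\Gamma']=[(Y'\times X)/\Gamma']$ in $\Kb(\Gamma\times\Theta)$. In particular, $[Y]=[Y']$ in $\Kb(\Gamma\times\Gamma')$.
\end{lemma}

\begin{proof}
The operation $Y\mapsto(Y\times X)/\Gamma'$ respects (R1) and (R3). It preserves affine bundles by \'etale descent, because $\Gamma'$ acts freely. A $\Gm$-action on $Y$ without fixed points induces one on $(Y\times X)/\Gamma'$, since a finite $\Gm$-orbit is a point. So Lemma~\ref{lemma:gm} deals with (R4). For the last claim, take $\Theta=X=\Gamma'$.
\end{proof}

Our finite groups have order divisible by $p$, so their actions on unipotent groups need not be linear. The next two lemmas show that (R2$'$) suffices in spite of this. Recall that over a perfect field, a smooth connected commutative unipotent group killed by $p$ is a \emph{vector group}, i.e., is isomorphic to a power of $\Ga$.

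\begin{lemma}\label{lemma:linear}
Let a finite group $\Gamma$ act, not necessarily faithfully, on a perfect field $\kappa$ of characteristic $p$. Let $W$ be a vector group over $\kappa$ on which $\Gamma$ acts by semilinear group automorphisms. Then $W$ has a finite filtration by smooth connected $\Gamma$-stable subgroups whose successive quotients are \emph{linear}, i.e., arise from $\kappa$-vector spaces with semilinear $\Gamma$-action.
\end{lemma}

\begin{proof}
Choose any vector space structure on $W$, and let $W'=\prod_{\gamma\in\Gamma}\gamma_*W$, where $\gamma_*$ denotes base change along $\gamma\colon\kappa\to\kappa$. The permutation action of $\Gamma$ on $W'$ is linear, and the action on $W$ gives an equivariant surjection $W'\to W$. Filtering $W$ by the images of a composition series of $W'$, we reduce to the case that $W\neq0$ is a quotient of a simple linear $W'$. We show that $W$ is then linear.

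Let $\tau$ be the $p$th power map of $\Ga$. The module $\cH=\Hom(W,\Ga)$ is a nonzero $\Gamma$-stable $\kappa[\tau]$-submodule of
\[
\Hom(W',\Ga)=\bigoplus_{i\geq0}\tau^i(W')^*.
\]
Each summand is a simple semilinear representation, as $\kappa$ is perfect. Let $d$ be the least degree of a nonzero element of $\cH$, and let $\cH_d\subset\cH$ consist of the elements of degree at most $d$. The projection $\cH_d\to\tau^d(W')^*$ is injective and nonzero, hence bijective. By induction on the degree it follows that $\cH=\bigoplus_{i\geq0}\tau^i\cH_d$. Now $\Hom(-,\Ga)$ is an anti-equivalence from vector groups to free $\kappa[\tau]$-modules of finite rank, so the equivariant homomorphism $W\to\cH_d^*$ is an isomorphism.
\end{proof}

\begin{lemma}\label{lemma:unipotent}
Let $\Gamma=\Gamma_1\times\Gamma_2$ act on a linear algebraic $k$-group $H$, and let $H\rtimes\Gamma$ act on a $k$-variety $X$. Let $B$, $E\subset B\times X$ and $A\subset B\times H$ be constructible $\Gamma$-sets. Suppose that for each $b\in B$, the fiber $A_b$ is a closed connected unipotent subgroup of $H$ and the fiber $E_b$ is an $A_b$-orbit. Then $[E]=[B]$ in $\Kb(\Gamma)$. If $B$ is bifree, then $E\sim B$.
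\end{lemma}

\begin{proof}
We will pass from $E$ to $B$ by (R1), (R2$'$) and (R3), using only varieties over $B$; this proves both claims. By noetherian induction we may shrink $B$. After passing to a component and its stabilizer, we may assume that $B$ is an integral variety. Let $\kappa$ be the perfect closure of its function field. The hypotheses are constructible conditions on $b$, so they hold at the geometric generic point. Thus the reduced generic fibers $A_\kappa$ and $E_\kappa$ are a smooth connected unipotent $\kappa$-group and a homogeneous space for it, with compatible semilinear actions of $\Gamma$.

It suffices to factor $E_\kappa\to\Spec\kappa$ as a tower of equivariant affine bundles. Indeed, such a tower is defined over $k(B)^{1/p^e}$ for some $e$. After shrinking $B$, it spreads out to a tower $E'\to\dots\to B'$ with equivariant bijective morphisms $E'\to E$ and $B'\to B$.

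Refining the lower central series by means of $p$th powers gives a central series $A_\kappa=A_0\supset A_1\supset\dots\supset A_r=1$ of smooth connected $\Gamma$-stable subgroups, with vector groups as quotients. Put $E_i=A_i\backslash E_\kappa$, so that $E_0=\Spec\kappa$ and $E_r=E_\kappa$. The group $A_i/A_{i+1}$ is central in $A_0/A_{i+1}$, which acts transitively on $E_{i+1}$. Hence all geometric points of $E_{i+1}$ have the same scheme-theoretic stabilizer in $A_i/A_{i+1}$, namely the kernel of the action. So $E_{i+1}\to E_i$ is an equivariant torsor under a quotient of $A_i/A_{i+1}$, which is again a vector group. By Lemma~\ref{lemma:linear}, it is a tower of equivariant affine bundles.
\end{proof}

We turn to the passage from varieties to modules. Let $\ell\neq p$, and let $T(\Gamma)$ be the split Grothendieck ring of $\ell$-permutation $\Z_\ell\Gamma$-modules. We use the following properties of Rickard's complex \cite[\S\S 3--4]{Ric94}.
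\begin{enumerate}[label=(\alph*)]
\item The terms of $C(X)$ may be chosen to be summands of sums of modules $\Z_\ell[\Gamma/\Gamma_x]$, where $\Gamma_x$ is the stabilizer of a point of $X$. We always choose them so.
\item If $\Gamma'\subset\Gamma$ is normal, then $C(X)^{\Gamma'}$ is homotopy equivalent to $C(X/\Gamma')$.
\item If $\Delta\subset\Gamma$ is an $\ell$-subgroup, then the Brauer quotient of $C(X)$ at $\Delta$ is homotopy equivalent to $C(X^\Delta)\otimes\F_\ell$ as a complex of $N_\Gamma(\Delta)$-modules.
\end{enumerate}
We also use Conlon's theorem \cite[\S 5.5]{Ben91} that an element of $T(\Gamma)$ is determined by the Brauer characters of its Brauer quotients at all $\ell$-subgroups.

\begin{lemma}\label{lemma:realization}
The rule $[X]\mapsto[C(X)]=\sum_i(-1)^i[C(X)^i]$ defines a ring homomorphism $\Kb(\Gamma)\to T(\Gamma)$. If $Y$ is a bifree $(\Gamma\times\Gamma')$-variety and $Y'$ is a bifree $(\Gamma'\times\Gamma'')$-variety, then
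\[
[C((Y\times Y')/\Gamma')]=[C(Y)\otimes_{\Z_\ell\Gamma'}C(Y')]\quad\text{in }T(\Gamma\times\Gamma'').
\]
\end{lemma}

\begin{proof}
By (c) and Conlon's theorem, $[C(X)]$ is determined by the Lefschetz numbers of $\gamma$ on $H_c^*(X^\Delta,\Q_\ell)$, where $\Delta$ is an $\ell$-subgroup and $\gamma\in N_\Gamma(\Delta)$ has order prime to $\ell$. These numbers respect (R1) and (R3), are multiplicative, and equal $1$ for $X=\bA^1$. If $E\to B$ is an equivariant affine bundle, then so is $E^\Delta\to B^\Delta$ (of locally constant rank), by averaging over $\Delta$. So they respect (R2) as well, and the first claim follows.

Now apply the additive functor of $\Gamma'$-invariants to the equality $[C(Y\times Y')]=[C(Y)\otimes C(Y')]$. On the left we use (b). On the right the terms are projective over $\Z_\ell\Gamma'$ by (a), so the norm map identifies their coinvariants with their invariants.
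\end{proof}

\section{Parabolic subgroups and cocharacters}

We recall some standard facts \cite[Proposition 2.1]{DM91}. Let $\Pi=N\ltimes R$ and $\Pi'=N'\ltimes R'$ be parabolic subgroups of a connected reductive group. They have a maximal torus in common; suppose that $N$ and $N'$ contain it. Then
\begin{equation}\label{eqn:intersection}
\Pi\cap\Pi'=(N\cap N')(N\cap R')(R\cap N')(R\cap R'),
\end{equation}
and all four factors are connected. The group $N\cap\Pi'$ is parabolic in $N$, with Levi factor $N\cap N'$ and unipotent radical $N\cap R'$. The group $(\Pi\cap\Pi')R$ is parabolic, with Levi factor $N\cap N'$ and unipotent radical $(\Pi\cap R')R$.

If $w\in S$, then also $P\cap{}^wM=(L\cap{}^wM)\ltimes(U\cap{}^wM)$ when $G$ is disconnected. Indeed, $\lambda$ takes values in ${}^wM$, and the projection $P\to L$ is $x\mapsto\lim_{t\to0}\lambda(t)x\lambda(t)^{-1}$. The same applies to $L\cap{}^wQ$, so the right side of \eqref{eqn:mackey} makes sense in our generality.

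For $g\in G$, define a subgroup of $L^\circ\times M^\circ$ by
\[
K_g=\{(l,m)\in L^\circ\times M^\circ: lgm^{-1}\in UgV\}.
\]
For $u\in U$, $v\in V$, $l\in L$ and $m\in M$, we have
\begin{equation}\label{eqn:transport}
K_{ugv}=K_g,\qquad K_{lgm^{-1}}={}^{(l,m)}K_g.
\end{equation}

\begin{lemma}\label{lemma:double-cosets}
\leavevmode
\begin{enumerate}
\item We have $G=USV$, and $S\cap P^\circ wQ^\circ=L^\circ wM^\circ$ for $w\in S$. In particular, $S$ is a finite union of $(L^\circ\times M^\circ)$-orbits.
\item If $w\in S$, then
\[
K_w=\{(xr_1,\;w^{-1}xw\,r_2): x\in L^\circ\cap{}^wM^\circ,\ r_1\in L\cap{}^wV,\ r_2\in M\cap w^{-1}Uw\}.
\]
\item For $g\in G$, the projection $\Pi_g$ of $K_g$ to $M^\circ$ is a parabolic subgroup. Let $R_g$ be its unipotent radical. There is a homomorphism $\zeta_g$ from $Z(L^\circ)^\circ$ to the center of $\Pi_g/R_g$ such that, for $z\in Z(L^\circ)^\circ$ and $m\in\Pi_g$, we have $(z,m)\in K_g$ if and only if $mR_g=\zeta_g(z)$.
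\end{enumerate}
\end{lemma}

\begin{proof}
Given $g\in G$, choose a maximal torus $T\subset P^\circ\cap{}^gQ^\circ$ of $G$. There are $u\in U$ and $v\in V$ with $u^{-1}Tu\subset L^\circ$ and $vg^{-1}Tgv^{-1}\subset M^\circ$. Then $u^{-1}gv^{-1}\in S$, so $G=USV$.

Next suppose that $w$ and $w'=uwv$ both lie in $S$. Choose maximal tori $T\subset L\cap{}^wM$ and $T'\subset L\cap{}^{w'}M$. Both $T$ and $u^{-1}T'u$ are maximal tori of $J=P^\circ\cap{}^wQ^\circ$, so $T'={}^xT$ with $x=uj$ and $j\in J$. Write $w'=xwy$, where $y=w^{-1}j^{-1}wv\in Q^\circ$. The element $x\in P^\circ$ conjugates one maximal torus of $L^\circ$ to another, so $x\in L^\circ$. Likewise $y$ conjugates $w'^{-1}T'w'$ to $w^{-1}Tw$, so $y\in M^\circ$. Together with the Bruhat decomposition, this proves (1).

A pair $(l,m)$ lies in $K_w$ exactly when some $j\in J$ satisfies $j\in lU$ and $w^{-1}jw\in mV$. So (2) follows from \eqref{eqn:intersection}. By (1) and \eqref{eqn:transport}, it is enough to prove (3) for $g=w\in S$. There it follows from (2), with $\zeta_w(z)=w^{-1}zwR_w$, because $Z(L^\circ)^\circ$ is a central subgroup of $L^\circ\cap{}^wM^\circ$.
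\end{proof}

In the next two lemmas, $H$ is a connected reductive $F$-stable subgroup of $G$, and $\Pi\subset H$ is an arbitrary parabolic subgroup with unipotent radical $R$. The first lemma is implicit in \cite{Bed85}, \cite{Lus07} and \cite{PWZ11}; we give the short proof.

\begin{lemma}\label{lemma:bedard}
There are a maximal torus $T\subset\Pi$ and an element $r\in R$ such that ${}^rF(T)=T$.
\end{lemma}

\begin{proof}
We use induction on $\dim\Pi$. Let $\Pi_1=(\Pi\cap F(\Pi))R$.

Suppose first that $\Pi_1=\Pi$. Then a Levi factor $N$ of $\Pi$ is contained in a Levi factor of $F(\Pi)$, and the two are equal for reasons of dimension. Write $N=F(N_0)$ with $N_0$ a Levi factor of $\Pi$, and choose $r\in R$ with ${}^rN=N_0$. The endomorphism $\ad r\circ F$ preserves $N_0$. It is conjugate to $F$ by the Lang--Steinberg theorem, so it has finitely many fixed points. Hence it preserves a maximal torus of $N_0$ \cite[\S 10]{Ste68}.

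If $\Pi_1\neq\Pi$, then by induction ${}^aF(T_1)=T_1$ for some maximal torus $T_1\subset\Pi_1$ and some $a\in R(\Pi\cap F(R))$. Write $a=r_1F(r_2)$ with $r_1,r_2\in R$. Then $T={}^{r_2}T_1$ and $r=r_2r_1$ have the required property.
\end{proof}

Let $\nu$ be a central cocharacter of $\Pi/R$, and let $n\geq1$. Define
\begin{align*}
A(\Pi)&=\{a\in\Pi:\wp(a)\in R\}^\circ,\\
\cC_n(\Pi,\nu)&=\{\beta\in\Hom(\Gm,\Pi):\wp(\beta(t))\text{ lies in the coset }\nu(t)^n\in\Pi/R\text{ for all }t\}.
\end{align*}

\begin{lemma}\label{lemma:cocharacters}
There is an integer $n\geq1$, depending only on $(H,F)$, with the following properties.
\begin{enumerate}
\item For every $(\Pi,\nu)$, the group $A(\Pi)$ is unipotent, and $\cC_n(\Pi,\nu)$ is nonempty and forms a single $A(\Pi)$-conjugacy class.
\item As $(\Pi,\nu)$ runs through an $H$-conjugacy class, the sets $\cC_n(\Pi,\nu)$ meet only finitely many $H$-conjugacy classes of cocharacters.
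\end{enumerate}
\end{lemma}

\begin{proof}
Fix an $F$-stable maximal torus $T_0\subset H$. If $y$ lies in its Weyl group, then a power of $yF$ acts on $X_*(T_0)$ as a positive power of $q$, so $\det(yF-1)\neq0$. Let $n=\prod_y|\det(yF-1)|$.

Choose $T$ and $r$ as in Lemma~\ref{lemma:bedard}, and let $\varphi=\ad r\circ F\colon T\to T$. The pair $(T,\varphi)$ is conjugate to some $(T_0,yF)$. Being central, $\nu$ lifts uniquely to $\tilde\nu\in X_*(T)$. By the choice of $n$, there is a unique $\beta\in X_*(T)$ with $(\varphi-1)\beta=n\tilde\nu$. Since $F(\beta(t))=r^{-1}\varphi(\beta(t))r$ lies in $\varphi(\beta(t))R$, we have $\beta\in\cC_n(\Pi,\nu)$. When $(\Pi,\nu)$ runs through a conjugacy class, there are finitely many possibilities for $y$ and for the conjugate of $\tilde\nu$ in $X_*(T_0)$, and hence for the class of $\beta$. So (2) will follow from (1).

Let $\mu$ be a cocharacter of $A(\Pi)$. Then $\mu$ and $F\circ\mu$ are cocharacters of $\Pi$ which agree modulo $R$, so they are conjugate. It follows that $\mu$ is $H$-conjugate to $F^i\circ\mu$ for all $i$. But $F^i\circ\mu=\mu^{q^j}$ for some $i,j>0$. Comparing weights in a faithful representation gives $\mu=1$. Thus $A(\Pi)$ contains no nontrivial torus, and so is unipotent.

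Finally, because $\nu$ is central, the pairs $(a,t)\in\Pi\times\Gm$ with $\wp(a)$ in the coset $\nu(t)^n$ form a closed subgroup. Let $\widehat A$ be its identity component. The elements of $\cC_n(\Pi,\nu)$ correspond to the homomorphic sections of the projection $\widehat A\to\Gm$. One section exists, and the kernel has identity component $A(\Pi)$, so $\widehat A=A(\Pi)\rtimes\Gm$. A section is determined by its image, which is a maximal torus of $\widehat A$. These maximal tori are all conjugate under $A(\Pi)$.
\end{proof}

It remains to identify the right side of \eqref{eqn:kernels}. Fix representatives $w$ for $L^F\backslash S^F/M^F$. After conjugating its second factor by $w^{-1}$, the variety indexed by $w$ in \eqref{eqn:kernels} becomes
\[
Z_w=(Y^L_{L\cap{}^wV}\times Y^M_{M\cap w^{-1}Uw})/(L\cap{}^wM)^F.
\]
Here $(l,m)$ is identified with $(lc,mw^{-1}cw)$ for $c\in(L\cap{}^wM)^F$, and $L^F\times M^F$ acts by left translation.

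\begin{lemma}\label{lemma:main-term}
The maps $(l,m)\mapsto lwm^{-1}$ define an $(L^F\times M^F)$-equivariant bijection
\[
\coprod_wZ_w\longrightarrow\{g\in S:F(g)\in UgV\}.
\]
\end{lemma}

\begin{proof}
For $g=lwm^{-1}$ with $l\in L$ and $m\in M$, the condition $F(g)\in UgV$ is equivalent to $\wp(l)w\wp(m)^{-1}\in UwV$. So the map is well defined by Lemma~\ref{lemma:double-cosets}(2), and it is clearly equivariant.

For surjectivity, let $g\in S$ satisfy $F(g)\in UgV$. Since $F(g)\in S$, Lemma~\ref{lemma:double-cosets}(1) shows that the orbit $L^\circ gM^\circ$ is $F$-stable. It therefore contains an $F$-fixed point. After translating $g$ by $L^F\times M^F$, we may assume that this point is one of our representatives $w$. Write $g=lwm^{-1}$ with $l\in L^\circ$ and $m\in M^\circ$. Then $(\wp(l),\wp(m))\in K_w$, say $\wp(l)=xr_1$ and $\wp(m)=w^{-1}xwr_2$ as in Lemma~\ref{lemma:double-cosets}(2). Choose $c\in L^\circ\cap{}^wM^\circ$ with $c^{-1}xF(c)=1$. The pair $(lc,mw^{-1}cw)$ defines a point of $Z_w$ mapping to $g$.

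For injectivity, suppose that $(l,m)\in Z_w$ and $(l',m')\in Z_{w'}$ have the same image. Put $c=l^{-1}l'$ and $d=m^{-1}m'$, so that $w=cw'd^{-1}$. Applying $F$ to this equation gives
\[
F(c)c^{-1}=wF(d)d^{-1}w^{-1}\in{}^wM.
\]
On the other hand, $F(c)c^{-1}=\wp(l)^{-1}\cdot c\,\wp(l')c^{-1}$ lies in ${}^wV$, because ${}^{cw'}V={}^{wd}V={}^wV$. Since $M\cap V=1$, both $c$ and $d$ are fixed by $F$. Hence $w=w'$, the element $c=wdw^{-1}$ lies in $(L\cap{}^wM)^F$, and the two points coincide.
\end{proof}

\section{Proofs of the main theorems}

Any variety with an $(L^F\times M^F)$-equivariant map to $G$ is bifree. This covers all the varieties in the next two proofs.

\begin{proof}[Proof of Theorem~\ref{theorem:localization}]
Let $\Gamma=L^F\times M^F$, and let $n$ be the integer attached to $H=M^\circ$ by Lemma~\ref{lemma:cocharacters}. Both $\lambda$ and $F\circ\lambda$ are centralized by $L$. So $\wp\circ\lambda$ is a cocharacter of $Z(L^\circ)^\circ$ which is centralized by $L$. For $g\in G$, put
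\[
\nu_g=\zeta_g\circ\wp\circ\lambda,
\]
a central cocharacter of $\Pi_g/R_g$. By \eqref{eqn:transport}, the pair $(\Pi_g,\nu_g)$ depends only on $UgV$, and
\begin{equation}\label{eqn:equivariance}
(\Pi_{lgm^{-1}},\nu_{lgm^{-1}})={}^m(\Pi_g,\nu_g)\qquad(l\in L,\ m\in M).
\end{equation}
In particular, these pairs fall into finitely many $M^\circ$-conjugacy classes. By Lemma~\ref{lemma:cocharacters}(2), only finitely many conjugacy classes of cocharacters of $M^\circ$ meet the sets $\cC_n(\Pi_g,\nu_g)$. Each such class is a homogeneous space for $M^\circ$. Their disjoint union $\cC$ is stable under $M^F$ and $\Gal(\ol\F_q/k)$, so it is a $\Gamma$-variety over $k$, and evaluation $\Gm\times\cC\to M^\circ$ is a $k$-morphism. Let
\[
E=\{(\omega,\beta)\in Z\times\cC:\beta\in\cC_n(\Pi_{b(\omega)},\nu_{b(\omega)})\}.
\]
By Lemma~\ref{lemma:double-cosets}(3), the condition on $\beta$ says that for all $t\in\Gm$ we have
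\begin{equation}\label{eqn:condition}
\beta(t)\in\Pi_{b(\omega)}\quad\text{and}\quad\bigl(\wp(\lambda(t)^n),\wp(\beta(t))\bigr)\in K_{b(\omega)}.
\end{equation}
So $E$ is constructible by Chevalley's theorem. The groups $A(\Pi_{b(\omega)})$ also form a constructible family, by Chevalley's theorem and the constructibility of fiberwise identity components \cite[9.7.12]{EGA}. Both are stable under $\Gamma$ and $\Gal(\ol\F_q/k)$. By Lemma~\ref{lemma:cocharacters}(1) and Lemma~\ref{lemma:unipotent}, we obtain $E\sim Z$.

Now let $\Gm$ act on $X\times\cC$ by
\[
t\cdot(\omega,\beta)=\bigl((\lambda(t)^n,\beta(t))\cdot\omega,\ \beta\bigr).
\]
This action is defined over $k$, and it commutes with $\Gamma$ because $\lambda$ is central in $L$. We claim that it preserves $E$. Let $(\omega,\beta)\in E$, and put $z=\lambda(t)^n$, $m=\beta(t)$ and $\omega'=(z,m)\cdot\omega$. Using $\omega\in Z$ and then \eqref{eqn:condition}, we find
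\begin{align*}
F(a(\omega'))=F(z)F(a(\omega))F(m)^{-1}&\in U\,F(z)\,b(\omega)\,F(m)^{-1}\,V\\
&=Uz\cdot\wp(z)\,b(\omega)\,\wp(m)^{-1}\cdot m^{-1}V\\
&=Uz\,b(\omega)\,m^{-1}V=U\,b(\omega')\,V.
\end{align*}
Thus $\omega'\in Z$. Since $m\in\Pi_{b(\omega)}$ and $\nu_{b(\omega)}$ is central, \eqref{eqn:equivariance} shows that $\omega$ and $\omega'$ give the same pair $(\Pi,\nu)$. Hence $(\omega',\beta)\in E$, as claimed.

By the hypothesis on $\Omega$, the action on $E$ has no fixed points. Partitioning $E$ into $(\Gm\times\Gamma)$-stable subvarieties and applying (R4), we get $E\sim0$. So $Z\sim0$, and $[Z]=0$ in $\Kb(\Gamma)$ by Lemma~\ref{lemma:operators}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:main}]
We begin with (1). The left side of \eqref{eqn:mackey} sends $[X]$ to $[(Y\times X)/M^F]$ with $Y=(Y_U^G\times Y_V^G)/G^F$. The right side has the same form with $Y=\coprod_wZ_w$. By Lemma~\ref{lemma:operators}, it suffices to show that these two varieties are related by $\sim$.

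By the Lang--Steinberg theorem, $(x,y)\mapsto(x^{-1}y,\wp(x),\wp(y))$ is an equivariant bijective morphism
\begin{equation}\label{eqn:triples}
(Y_U^G\times Y_V^G)/G^F\longrightarrow\{(g,u,v)\in G\times U\times V:F(g)=u^{-1}gv\}.
\end{equation}
The target projects onto $\{g\in G:F(g)\in UgV\}$. The fiber over $g$ is a coset of the subgroup $\{(u,v):u^{-1}gv=g\}\cong U\cap{}^gV$ of $U\times V$, which is connected and unipotent. So Lemma~\ref{lemma:unipotent} gives
\[
(Y_U^G\times Y_V^G)/G^F\sim\{g\in S:F(g)\in UgV\}\sqcup\{g\in G\setminus S:F(g)\in UgV\}.
\]
The first piece is $\sim\coprod_wZ_w$ by Lemma~\ref{lemma:main-term} and (R3).

To the second piece we apply Theorem~\ref{theorem:localization} with $X=G$, $a=b=\mathrm{id}$ and $\Omega=G\setminus S$. Suppose that $g$ is fixed by $(\lambda^n,\beta)$. Then the image of $\lambda$ lies in ${}^gM$, and hence in a maximal torus of ${}^gM$. This torus centralizes $\lambda$, so it lies in $L$, and $g\in S$. Thus the hypothesis holds, the second piece is $\sim0$, and (1) is proved.

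For (2), let $L\ltimes U'$ be another parabolic $k$-subgroup, and put
\[
Y(U',U)=\{(x,u',u)\in G\times U'\times U:\wp(x)=u'u\}.
\]
The group $G^F\times L^F$ acts by $(h,l)\cdot(x,u',u)=(hxl^{-1},lu'l^{-1},lul^{-1})$, and the locus $u'=1$ is $Y_U^G$. Apply Theorem~\ref{theorem:localization} with $M=Q=G$ and $V=1$, taking
\[
X=\Omega=G\times(U'\setminus\{1\}),\qquad(l,h)\cdot(g,u')=(lgh^{-1},lu'l^{-1}),
\]
and $a(g,u')=g$, $b(g,u')=u'^{-1}g$. The hypothesis holds because the centralizer of $\lambda^n$ in $U'$ is $L^\circ\cap U'=1$. Under $x=g^{-1}$, the resulting set $Z$ is the locus $u'\neq1$ in $Y(U',U)$. Therefore $Y(U',U)\sim Y_U^G$.

As in the proof of \cite[Theorem 1.6]{DL76}, the map $(x,u',u)\mapsto(xu',u,F(u'))$ is an equivariant bijective morphism $Y(U',U)\to Y(U,F(U'))$. Applying the previous paragraph twice, we get
\[
Y_U^G\sim Y(U',U)\sim Y(U,F(U'))\sim Y_{F(U')}^G.
\]
The last term does not involve $U$, so (2) follows from Lemma~\ref{lemma:operators}.
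\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:bimodules}]
In both cases, Theorem~\ref{theorem:main} (with $k=\ol\F_q$) and Lemma~\ref{lemma:realization} show that $C_1$ and $C_2$ have the same class in the split Grothendieck group of $\ell$-permutation bimodules. The Krull--Schmidt theorem over $\Z_\ell$ turns this equality into the stated isomorphism.
\end{proof}

\begin{remark}
Many authors, including \cite{BDR17}, use the variety $\{xU\in G/U:\wp(x)\in UF(U)\}$ instead of $Y_U^G$. It is the quotient of $Y_{F(U)}^G$ by $U\cap F(U)$. By Lemma~\ref{lemma:unipotent} and Theorem~\ref{theorem:main}(2), it has the same class as $Y_U^G$ in $\Kb(G^F\times L^F)$. So Corollary~\ref{cor:bimodules} holds with this convention too.
\end{remark}

\begin{proof}[Proof of Proposition~\ref{prop:sharp}]
In (1) and (2), the tori $L$ and $M$ are not $G^F$-conjugate, so $S^F$ is empty. We have $R_L^G(1)=1+\mathrm{St}$ and $R_M^G(1)=1-\mathrm{St}$, where $\mathrm{St}$ is the Steinberg character. Hence the trivial representation of $G^F$ occurs in the cohomology of both complexes, and (1) follows from the K\"unneth formula.

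For (2), take $L$ diagonal and $U$ upper triangular. Choose $h\in\SL_2(\F_{q^2})$ with ${}^hL=M$ and ${}^hU=V$. Then $s=\wp(h)$ is antidiagonal, say $se_2=ce_1$ with $c\in k^\times$. A point $x$ lies in $Y_V^G$ if and only if $y=xh$ satisfies $\wp(y)\in Us$, that is, $F(y)e_2=c\,ye_1$. So the second column $(\xi,\eta)$ of $y$ identifies $Y_V^G$ with the Drinfeld curve $\xi^q\eta-\xi\eta^q=c$. The group $U^F$ acts simply transitively on the fibers of $\eta\colon Y_V^G\to\Gm$. Since $Y_U^G=G^FU$, the left side of \eqref{eqn:kernels} is the class of $(U\times Y_V^G)/U^F$. This is a $\Ga$-torsor over $Y_V^G/U^F$, so its class is $\LL(\LL-1)$.

For (3), let $L=M=\GL_2\times\GL_1$, and let $P=Q$ be block lower triangular. Let $\Delta\subset\GL_2(\F_q)\subset L^F$ be the stabilizer of the vector $e_1$, embedded diagonally in $L^F\times M^F$. The Euler characteristic $X\mapsto\chi_c(X^\Delta)$ respects (R1), (R3), and (R2) for vector bundles, and it sends $\LL$ to $1$. We evaluate it on both sides of \eqref{eqn:kernels}.

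Since $q>2$, the centralizer of $\Delta$ in $G$ is $D=Z(L)\ltimes U_{13}$, where $U_{13}$ is the root group of the upper right matrix entry. In particular $D\cap U=1$. By \eqref{eqn:triples}, the $\Delta$-fixed points on the left side correspond to $D^F$, so there are $q(q-1)^2$ of them. Lemma~\ref{lemma:double-cosets}(1), applied to the block upper triangular parabolic, gives $D\cap S=Z(L)$. So by Lemma~\ref{lemma:main-term}, the fixed points on the right side correspond to $Z(L)^F$, and there are only $(q-1)^2$ of them.
\end{proof}

\end{document}
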